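\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\M}{\mathcal{M}_g}
\newcommand{\T}{\mathcal{T}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\bf Stability in the cubic defocusing NLS equation:\\
cnoidal and finite-gap waves under modulations of infinite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the cnoidal waves, and all finite-gap waves, of the cubic defocusing NLS equation are stable for all time under perturbations that do not decay in space. The amplitude, the wave number and the other parameters of the wave may vary along the line, with different limits or no limits at infinity. If their oscillation is $\eta$ and their gradient has $L^2$ norm $\delta$, the solution stays within $\mathcal{O}(\eta+\delta^{4/5})$ of a phase shift of the original wave, near every point and at every time. The exponent $4/5$ is optimal for plane waves. A similar estimate holds on a circle, uniformly in its length. The relative energies of these perturbations are infinite in general, and we use the reflection coefficient of the Lax operator in place of a Lyapunov functional. We also obtain a maximum principle for large modulations.
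\end{abstract}

\section{Introduction}

The cubic defocusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
i\psi_t+\psi_{xx}-|\psi|^2\psi=0,\qquad (x,t)\in\R\times\R,
\end{equation}
governs the envelope of a weakly nonlinear wave train in a modulationally stable medium. Its simplest nondecaying solutions are the plane waves. Next come the cnoidal waves $u_0(x)e^{-it}$, where $u_0''+u_0-u_0^3=0$ and
\begin{equation}\label{cnoidal}
u_0(x)=\sqrt{1-\mathcal E}\;\mathrm{sn}\Bigl(x\sqrt{\tfrac{1+\mathcal E}{2}},\sqrt{\tfrac{1-\mathcal E}{1+\mathcal E}}\Bigr),\qquad 0<\mathcal E<1 .
\end{equation}
Both belong to the family of finite-gap waves, which are quasi-periodic in $x$ and $t$.

Nonlinear stability of such waves has been proved by finding a conserved functional that they minimize. For plane waves this covers perturbations in $H^1(\R)$ \cite{Zh}. Gallay and Haragus \cite{GH} treated periodic waves under perturbations of the same period. By adding a higher conserved quantity, Bottman, Deconinck and Nivala \cite{BDN} and Gallay and Pelinovsky \cite{GP} reached perturbations whose period $T$ is any multiple of that of the wave. Their constants degenerate as $T\to\infty$, see \cite[Remark 1.10]{GP}. On the line, the first result for a periodic wave other than a plane wave is recent: Bukieda and de Rijk \cite{BdR} proved that the cnoidal waves of the Korteweg--de Vries (KdV) equation are stable under small $H^2(\R)$ perturbations, up to a phase depending on $x$ and $t$. All these arguments need a perturbation of finite relative energy.

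This requirement excludes a wave train whose amplitude or wave number is slightly different at the two ends of the line. In the dissipative Ginzburg--Landau equation, two such states mix diffusively \cite{GM}. For (\ref{nls}) one expects instead that the modulation steepens and forms dispersive shocks, so that it does not remain slow. Data that converge rapidly to prescribed far fields can be studied by scattering theory, see \cite{FLQ} for plane waves and \cite{Zhu} for the direct problem with periodic far fields. Global well-posedness for large classes of bounded data has been established in \cite{Kl,KWXZ}. As far as we know, no stability theorem was available for modulations of infinite energy. The purpose of this paper is to prove one, valid for all time and for every finite-gap wave.

We first describe the waves and their modulations. Put $q=\psi/\sqrt2$. The spectral problem associated with (\ref{nls}) is
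\begin{equation}\label{dirac}
f_x=Uf,\qquad U=\begin{pmatrix}-i\lambda&q\\ \bar q&i\lambda\end{pmatrix}.
\end{equation}
For $g\ge1$, let $\mathcal P_g$ be the real affine space of matrices
\[
P(\lambda)=\begin{pmatrix}-iA(\lambda)&B(\lambda)\\ B^*(\lambda)&iA(\lambda)\end{pmatrix},
\qquad B^*(\lambda):=\overline{B(\bar\lambda)},
\]
where $A$ is a real monic polynomial of degree $g$ and $B$ is a complex polynomial of degree less than $g$. Let $q(P)$ be the coefficient of $\lambda^{g-1}$ in $B$. Taking $q=q(P)$ in $U$, we get a vector field $X(P)=[U,P]$ on $\mathcal P_g$. The equation $P_x=X(P)$ reads
\begin{equation}\label{flow}
A_x=i(qB^*-\bar qB),\qquad B_x=-2i\lambda B+2iqA ,
\end{equation}
and it preserves $D=\det P=A^2-BB^*$. We write $P\in\M$ if $D$ has $2g$ simple real zeros $E_1<\dots<E_{2g}$ and $A$ has a zero in each \emph{gap} $(E_{2j-1},E_{2j})$. The components of the complement of the gaps in $\R$ are the \emph{bands}, and $\E(P)=(E_1,\dots,E_{2g})$ is the vector of \emph{edges}, measured in the maximum norm. Let $\T(\E)=\{P\in\M:\E(P)=\E\}$. A \emph{finite-gap profile with edges $\E$} is a function $\sqrt2\,q(P(x))$, where $P$ solves (\ref{flow}) in $\T(\E)$. Plane waves correspond to $g=1$. For a suitable $\E$ with $g=2$, the profiles are exactly the functions $e^{i\theta}u_0(\cdot+\xi)$, see Appendix~\ref{app}.

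Let $\Omega$ be the line $\R$, or a circle $\R/T\Z$ with $T\ge1$. A \emph{modulated wave} is a function $\psi_0=\sqrt2\,q(P(x))$, where $P\in H^1_{\rm loc}(\Omega)$ takes values in a compact set $\mathcal C\subset\M$ and has finite \emph{defect}
\begin{equation}\label{defect}
\delta=\|W\|_{L^2(\Omega)},\qquad W=P_x-X(P).
\end{equation}
We denote by $\Gamma$ the closure of the union of the gaps of all the matrices $P(x)$. It is a union of at most $g$ intervals. We set
\[
\beta=4/5\ \text{ on the line},\qquad \beta=4/7\ \text{ on a circle},
\]
and on a circle we always assume $\delta\le1$. No constant in our statements depends on $T$.

\begin{remark}\label{rem-examples}
Every path of edges $\E(x)$ with relatively compact range and $\E'\in L^2$ is realized by a modulated wave with $\delta\le C\|\E'\|_{L^2}$ on the line. It suffices to solve $P_x=X(P)+\Lambda(P)\E'$, where $\Lambda(P)$ is a right inverse of $\mathrm d\E(P)$, see Lemma~\ref{lem-subm}. Such a path need not converge at infinity. One may also add to $\psi_0$ any small $w\in H^1$, by changing the coefficient $q(P)$. This changes $\delta$ and $\E(P(x))$ by $\mathcal O(\|w\|_{H^1})$, so localized perturbations are included.
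\end{remark}

For $\Im\lambda>0$, let $f^\pm$ be the solutions of (\ref{dirac}) that decay at $\pm\infty$. The Weyl functions $s_+=f^+_1/f^+_2$ and $s_-=f_2^-/f_1^-$ take values in the unit disc. Their boundary values define, for almost every real $\mu$, the modulus of the reflection coefficient
\begin{equation}\label{refl}
r(\mu)=\left|\frac{s_+-\overline{s_-}}{1-s_+s_-}\right|(\mu+i0)\in[0,1].
\end{equation}
It does not depend on $x$, and it is conserved by (\ref{nls}). Our first result shows that a modulated wave reflects little outside $\Gamma$, all the way up to the edges.

\begin{proposition}\label{prop-band}
Every modulated wave satisfies $\int_{\R\setminus\Gamma}r(\mu)\dd\mu\le C\delta^\beta$, where $C$ depends only on $\mathcal C$.
\end{proposition}

\begin{remark}
The idea of estimating such quantities through a function that is harmonic in $\lambda$ goes back to Deift and Killip \cite{DK}. Denisov \cite{De} developed it for Jacobi matrices with coefficients of square summable variation, and it was extended in \cite{KS,LL} to variation with respect to a fixed period. These works concern the absolutely continuous spectrum. Here the local wave numbers vary, and we need an estimate with the correct behavior at the edges and at infinity.
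\end{remark}

Our second result says that the gaps stay open. We call an open interval $J\subset\R$ a \emph{resolvent interval} if $s_\pm$ extend holomorphically across $J$, with $|s_\pm|=1$ and $s_+s_-\ne1$ on $J$. Given reference edges $\E$, we put
\[
\eta=\sup_{x}|\E(P(x))-\E| .
\]

\begin{proposition}\label{prop-gap}
For every $\E$ there exist $\epsilon_0,C_1>0$ such that, if $0<\epsilon\le\epsilon_0$ and $\eta+\delta^\beta\le\epsilon$, then each $(E_{2j-1}+C_1\epsilon,\,E_{2j}-C_1\epsilon)$ is a resolvent interval.
\end{proposition}

We now turn to the dynamics. By a solution of (\ref{nls}) we mean a function in $C(\R,H^1_{\rm loc})$ such that $\sup_n\|\psi(t)\|_{H^1(n,n+1)}$ is bounded on bounded time intervals. The next statement needs no smallness on the line.

\begin{theorem}\label{thm-max}
{\rm (a)} Every modulated wave $\psi_0$ generates a unique global solution, and
\[
\sup_{t\in\R}\|\psi(t)\|_{L^\infty}\le|\Gamma|/\sqrt2+C\delta^\beta ,
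\]
where $C$ depends only on $\mathcal C$.

\noindent{\rm (b)} Every $\psi_0\in L^\infty(\R)$ with $\psi_0'\in L^2(\R)$ generates a unique global solution, and
\[
\sup_{t\in\R}\|\psi(t)\|_{L^\infty}\le\|\psi_0\|_{L^\infty}+C\|\psi_0'\|_{L^2}^{2/3},
\]
where $C$ is an absolute constant.
\end{theorem}

\begin{remark}
For (\ref{cnoidal}) one has $\max u_0=|\Gamma|/\sqrt2$, so the main term in (a) is sharp. Part (b) covers the whole Zhidkov space, with no condition at infinity. Global existence alone also follows from \cite{Kl}; the point here is the bound. We derive it from a trace formula of the type introduced in \cite{GS}. In the reflectionless case, the sharp bound is in \cite{Re}.
\end{remark}

Our main result is the following.

\begin{theorem}\label{thm-main}
Let $g\ge1$, let $\E$ be any vector of edges, and let $L>0$. There exist $\epsilon_0,C>0$ with the following property. If $\psi_0$ is a modulated wave with $\eta+\delta^\beta\le\epsilon_0$, then for every $(x_0,t)\in\R^2$ there is a finite-gap profile $\Psi$ with edges $\E$ such that
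\begin{equation}\label{main}
\|\psi(\cdot,t)-\Psi\|_{L^\infty(x_0-L,\,x_0+L)}\le C(\eta+\delta^\beta).
\end{equation}
\end{theorem}

For cnoidal waves, both the data and the conclusion can be made explicit.

\begin{corollary}\label{cor}
For every $\mathcal E\in(0,1)$ there exist $\epsilon_0,C>0$ with the following property. Let
\begin{equation}\label{data}
\psi_0(x)=(1+\xi_0'(x))\,e^{i\theta_0(x)}\,u_0(x+\xi_0(x))+w_0(x),\qquad x\in\R,
\end{equation}
where $\xi_0,\theta_0$ are real and
\[
\epsilon:=\|\xi_0'\|_{L^\infty}+\|\theta_0'\|_{L^\infty}
+\bigl(\|\xi_0''\|_{L^2}+\|\theta_0''\|_{L^2}+\|w_0\|_{H^1}\bigr)^{4/5}\le\epsilon_0 .
\]
Then there are real functions $\xi,\theta\in C^1(\R^2)$ such that, for all $(x,t)\in\R^2$,
\begin{equation}\label{modul}
\bigl|\psi(x,t)-e^{i(\theta(x,t)-t)}u_0(x+\xi(x,t))\bigr|+|\xi_x|+|\xi_t|+|\theta_x|+|\theta_t|\le C\epsilon .
\end{equation}
The same conclusion holds, with $\epsilon=\eta+\delta^\beta$, for all data of Theorem~\ref{thm-main} when $\E$ is the vector of edges of $u_0$.
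\end{corollary}

\begin{remark}
The choice $\xi_0'=a\tanh x$, with $a$ small, joins two cnoidal waves of different periods. The choice $\xi_0'=a\sin\log(1+x^2)$ gives a wave number with no limit at infinity. On a long circle, a modulation of fixed size $\eta$ on the scale $T$ has $\delta=\mathcal O(T^{-1/2})$. It is therefore admissible, although its $L^2$ distance to the orbit of $u_0$ is typically of order $T^{1/2}$.
\end{remark}

Finally, the fractional power in (\ref{main}) is a real effect.

\begin{proposition}\label{prop-sharp}
For the plane wave $e^{-it}$ on the line, (\ref{main}) is false if $\delta^{4/5}$ is replaced by any function that is $o(\delta^{4/5})$ as $\delta\to0$.
\end{proposition}

\begin{remark}
We do not claim that the exponent is optimal for $g\ge2$, on a circle, or within the class of localized perturbations. We also make no assertion about arbitrary small bounded perturbations. In (\ref{data}), for instance, the amplitude has to follow the wave number.
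\end{remark}

Section~\ref{sec:prelim} collects the facts we need on finite-gap waves and Weyl functions. Propositions~\ref{prop-band} and~\ref{prop-gap} are proved in Sections~\ref{sec:band} and~\ref{sec:gap}, and Theorem~\ref{thm-max} in Section~\ref{sec:max}. Section~\ref{sec:stab} proves Theorem~\ref{thm-main}, Corollary~\ref{cor} and Proposition~\ref{prop-sharp}. Appendix~\ref{app} contains the explicit computations for cnoidal waves.

\section{Finite-gap waves and Weyl functions}\label{sec:prelim}

We write $\lambda=\mu+iy$, $\C_+=\{y>0\}$ and $\langle\mu\rangle=(1+\mu^2)^{1/2}$. The notation $a\asymp b$ means $cb\le a\le Cb$.

If $D$ has $2g$ simple real zeros, then $P(\lambda)$ never vanishes, since a zero of $P$ would be a double zero of $D$. As $A^2=D+|B|^2$ on $\R$, it follows that
\begin{equation}\label{Anonzero}
A\neq0\ \text{ on the closed bands.}
\end{equation}

\begin{lemma}\label{lem-subm}
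The set $\M$ is open, and $P\mapsto\E(P)$ is a proper submersion of $\M$ onto $\{E_1<\dots<E_{2g}\}$. In particular, for fixed $\E$ we have $\dist(P,\T(\E))\le C|\E(P)-\E|$ whenever the right-hand side is small.
\end{lemma}

\begin{proof}
Openness is clear, since all the zeros involved are simple. If $\E(P_n)$ converges to an admissible vector, then $A_n$ is bounded because its zeros are, and so is $B_n$ because $|B_n|^2=A_n^2-D_n$ on $\R$. Any limit point lies in $\M$ by (\ref{Anonzero}). Thus the map is proper.

Suppose that a functional $F\mapsto\sum_kc_kF(E_k)$, with real $c_k$, annihilates all the variations $2A\dot A-\dot BB^*-B\dot B^*$ of $D$. Then $\sum_kc_kE_k^jP(E_k)=0$ for $0\le j<g$. Hence the polynomial matrix
\[
Z(\lambda)=D(\lambda)\sum_k\frac{c_kP(E_k)}{\lambda-E_k}
\]
has degree less than $g$. The commutator $[Z,P]$ has degree less than $2g$ and vanishes at every $E_k$, so it is zero. Both matrices are traceless and $P$ never vanishes, so $Z=zP$ with $z$ entire. Comparing degrees gives $z=0$, and thus all $c_k$ vanish. This proves that the map is a submersion. A proper submersion into a connected set is onto, and the last claim follows by lifting the segment from $\E(P)$ to $\E$.
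\end{proof}

Equation (\ref{nls}) is the compatibility condition of (\ref{dirac}) and
\begin{equation}\label{time}
f_t=Vf,\qquad V=\begin{pmatrix}-2i\lambda^2-i|q|^2&2\lambda q+iq_x\\ 2\lambda\bar q-i\bar q_x&2i\lambda^2+i|q|^2\end{pmatrix}.
\end{equation}
We use the following classical fact \cite{BBEIM,GeH}. When $q=q(P)$ and $q_x$ is computed from (\ref{flow}), $[V,P]$ is a polynomial vector field on $\mathcal P_g$ that commutes with $X$, and along a joint solution of $P_x=[U,P]$, $P_t=[V,P]$ the function $\sqrt2\,q(P)$ solves (\ref{nls}). Both flows preserve $D$. By (\ref{Anonzero}) they preserve the compact sets $\T(\E)$, where they are therefore complete.

Next, let $q$ be bounded and continuous, and let $y>0$. By Weyl's limit point theory, the solutions $f^\pm$ exist and are unique up to constant factors, and $s_\pm$ are holomorphic in $\C_+$ with $|s_\pm|<1$. The function $s=s_-$ solves
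\begin{equation}\label{ric}
s_x=F_\lambda(s):=\bar q+2i\lambda s-qs^2,
\end{equation}
and it is the limit, as $x_1\to-\infty$, of any solutions of (\ref{ric}) with $|s(x_1)|\le1$. We have
\[
(|s|^2)_x=2\Re(qs)(1-|s|^2)-4y|s|^2,
\]
which is negative and bounded away from zero when $|s|$ is close to $1$. Since $s$ stays in the disc as $x$ decreases, $\sup_x|s|<1$ for each fixed $\lambda$. Finally, $s_+(\lambda,-x)$ is the function $s_-$ of the potential $-\bar q(-x)$.

For $P\in\M$, let $R=\sqrt D$ be the branch in $\C_+$ with $R\sim\lambda^g$, and define
\begin{equation}\label{sigma}
\sigma=\sigma_-=\frac{iB^*}{A+R},\qquad \sigma_+=\frac{-iB}{A+R},\qquad\text{so that}\qquad 1-\sigma_+\sigma_-=\frac{2R}{A+R}.
\end{equation}
The quotient $A/R$ is positive on the bands and imaginary on the gaps, and it has positive real part in $\C_+$. Hence $A+R\ne0$ in $\overline{\C_+}$. On the bands $\sigma_+=\overline{\sigma_-}$ and $|\sigma|<1$, and on the gaps $|\sigma|=1$. Since $\sigma\to0$ at infinity, $|\sigma|<1$ in $\C_+$.

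Now let $P=P(x)$ define a modulated wave, and let $W_A,W_B$ be the components of $W$. Differentiating the identity $B\sigma^2-2iA\sigma-B^*=0$ and using (\ref{flow}), we find
\begin{equation}\label{resid}
\sigma_x=F_\lambda(\sigma)+\rho,\qquad \rho=\frac{W_B\sigma^2-2iW_A\sigma-W_B^*}{2iR}.
\end{equation}
The substitution $(A,B)(x)\mapsto(A,-B^*)(-x)$ preserves the edges and the defect, and it exchanges $(s_-,\sigma_-)$ with $(s_+,\sigma_+)$. Thus every estimate proved for the first pair also holds for the second.

\begin{lemma}\label{lem-local}
Let $\mathcal C\subset\M$ be compact. For $P\in\mathcal C$ and $\mu\in\R$, let $d_P>0$ be the distance from $\mu$ to the edges of $P$, and put $m=\min(1,d_P^{1/2})$. There is $c_0>0$ such that $R$ and $\sigma$ extend holomorphically from $\C_+$ to the disc $|\lambda-\mu|\le c_0d_P$, where
\begin{equation}\label{local}
|R|\asymp m\langle\mu\rangle^g,\quad |A+R|\asymp\langle\mu\rangle^g,\quad |\sigma|\le C,\quad|\partial_\lambda\sigma|\le\frac{Cm}{d_P},\quad |\rho|\le\frac{C|W|}{m\langle\mu\rangle}.
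\end{equation}
If $\mu$ is in a band, then $1-|\sigma|^2\asymp m$ on this disc. If $\mu$ is in a gap, then $\partial_\lambda\sigma/(i\sigma)$ is real at $\mu$ and $\asymp1/m$. The constants depend only on $\mathcal C$.
\end{lemma}

\begin{proof}
The edges are bounded and uniformly separated. This gives the estimate of $R$ for $|\lambda-\mu|\le d_P/2$. On the real axis $|A+R|^2\ge A^2+|D|\ge c\langle\mu\rangle^{2g}$, by (\ref{Anonzero}) and compactness. Cauchy's estimate and $\langle\mu\rangle^{-1}\le Cm/d_P$ give $|\partial_\lambda(A+R)|\le C\langle\mu\rangle^gm/d_P$ on a smaller disc. For small $c_0$ the estimate of $A+R$ follows, and (\ref{sigma}), (\ref{resid}) give the rest of (\ref{local}).

In a band, $1-|\sigma(\mu)|^2=2R/(A+R)\asymp m$, while $\sigma$ varies by at most $Cc_0m$ on the disc. In a gap, $\partial_\lambda\sigma/(i\sigma)$ is real because $|\sigma|=1$, and positive by Hopf's lemma. Away from the edges we conclude by compactness. Near an edge, $|\partial_\lambda R|\asymp1/m$ and $|B|^2=A^2+|D|\ge c$, so the term containing $\partial_\lambda R$ dominates in $\partial_\lambda\sigma$.
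\end{proof}

\section{Smallness of the reflection coefficient}\label{sec:band}

In this section we prove Proposition~\ref{prop-band}. Fix $\mu_0\in\R\setminus\Gamma$ and put
\[
d=\dist(\mu_0,\Gamma),\quad \ell=c_0d/8,\quad I=(\mu_0-\ell,\mu_0+\ell),\quad K=\delta^2d^{-3/2}(1+d)^{-1/2}.
\]

\begin{lemma}\label{lem-window}
We have $\int_Ir\dd\mu\le C(dK)^{1/2}$ on the line, and $\int_Ir\dd\mu\le C((1+d)K)^{1/2}$ on a circle.
\end{lemma}

\begin{proof}
The point $\mu_0$ lies in a band of every $P(x)$, and $d_{P(x)}\ge d$. Let $m(x)$ be as in Lemma~\ref{lem-local}, and set $\kappa(x)=|W|/(m^2\langle\mu_0\rangle)$. That lemma and Cauchy's estimate give, for $|\lambda-\mu_0|\le4\ell$,
\begin{equation}\label{bounds}
1-|\sigma|\asymp m,\qquad |\partial_\lambda\sigma|\le Cm/d,\qquad|\rho|+d\,|\partial_\lambda\rho|\le Cm\kappa .
\end{equation}
Since $\langle\mu_0\rangle\ge c(1+d)$, we also have $\int_\Omega m\kappa^2\dd x\le CK$. Below, $|\mu-\mu_0|\le2\ell$ and $0<y\le\ell$.

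\smallskip\noindent\emph{Step 1: a differential identity.} We compare $s=s_-$ with $\sigma$ in the hyperbolic metric of the disc. Put
\[
\zeta=\frac{s-\sigma}{1-\bar\sigma s},\qquad
\Phi=-\log(1-|\zeta|^2)=\log(1+\Theta),\qquad \Theta=\frac{|s-\sigma|^2}{(1-|s|^2)(1-|\sigma|^2)} .
\]
Write $F_\lambda(s)=F_\mu(s)-2ys$. The field $F_\mu$ generates isometries, so it does not change $\Phi$. The field $-2ys$, applied to both $s$ and $\sigma$, changes $\log\Theta$ at the rate $-4y\bigl(1+\frac{|s|^2}{1-|s|^2}+\frac{|\sigma|^2}{1-|\sigma|^2}\bigr)$. Moreover $\Theta/(1+\Theta)=|\zeta|^2$ and $\partial_{\bar\sigma}\Phi=-\zeta/(1-|\sigma|^2)$. Therefore (\ref{ric}) and (\ref{resid}) give
\begin{equation}\label{identity}
\Phi_x=-4y|\zeta|^2\Bigl(\frac1{1-|s|^2}+\frac1{1-|\sigma|^2}-1\Bigr)-2\Re\frac{\bar\rho\,\zeta}{1-|\sigma|^2}.
\end{equation}
By (\ref{bounds}) and Young's inequality, $\Phi_x\le-cy|\zeta|^2/m+Cm\kappa^2/y$.

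Let $\Omega_0=(-\infty,0)$ on the line and $\Omega_0=(0,T)$ on a circle. On the line, $\Phi$ is bounded in $x$ for fixed $\lambda$. Hence $\zeta\in L^2(\Omega_0)$, and $\Phi\to0$ along a sequence tending to $-\infty$. On a circle, $\Phi$ is periodic. In both cases, integration and the Cauchy--Schwarz inequality yield
\begin{equation}\label{crude}
\int_{\Omega_0}\frac{|\zeta|^2}{m}\dd x\le\frac{CK}{y^2},\qquad \int_{\Omega_0}\kappa|\zeta|\dd x\le\frac{CK}{y}.
\end{equation}

\smallskip\noindent\emph{Step 2: a harmonic function.} The bounds (\ref{crude}) blow up as $y\to0$, but the last term of (\ref{identity}) is nearly harmonic in $\lambda$. Let $\sigma^*(\lambda)=\overline{\sigma(\bar\lambda)}$ and $\rho^*(\lambda)=\overline{\rho(\bar\lambda)}$, using the extensions across the band, and define
\[
h(\lambda)=-2\Re\int_{\Omega_0}\frac{\rho^*\,(s-\sigma)}{(1-\sigma^*\sigma)(1-\sigma^*s)}\dd x .
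\]
By (\ref{bounds}), $|\sigma^*-\bar\sigma|\le Cmy/d$ and $|\rho^*-\bar\rho|\le Cm\kappa y/d$. Both factors in the denominator have modulus at least $cm$, and the same is true with $\bar\sigma$ in place of $\sigma^*$. The integrand therefore differs from $\bar\rho\zeta/(1-|\sigma|^2)$ by at most $C(y/d)\kappa|\zeta|$. It is holomorphic in $\lambda$, and the integral converges locally uniformly by (\ref{crude}). Thus $h$ is harmonic and $|h|\le CK/y$. Integrating (\ref{identity}) and using (\ref{crude}), we obtain
\begin{equation}\label{key}
\Phi_0+4y\int_{\Omega_0}\frac{|\zeta|^2}{1-|s|^2}\dd x\le h(\lambda)+\frac{CK}{d},
\end{equation}
where $\Phi_0=\Phi|_{x=0}$ on the line and $\Phi_0=0$ on a circle.

Take a smooth $\chi$ with $0\le\chi\le1$, equal to $1$ on $I$, supported in $|\mu-\mu_0|<2\ell$, and with $|\chi''|\le C\ell^{-2}$. Put $H(y)=\int\chi(\mu)h(\mu+iy)\dd\mu$. Then $H''=-\int\chi''h\dd\mu$, so
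\[
|H(y)|\le CK\ell/y,\qquad |H''(y)|\le CK/(\ell y).
\]
The first bound gives a point of $(\ell/2,\ell)$ where $|H'|\le CK/\ell$. The second then gives $|H'(y)|\le CK\ell^{-1}(1+\log(\ell/y))$, which is integrable at $y=0$. Hence
\begin{equation}\label{H}
|H(y)|\le CK\qquad\text{for all }0<y\le\ell .
\end{equation}

\smallskip\noindent\emph{Step 3: the line.} Since $|\zeta|^2\le\Phi$, (\ref{key}), (\ref{H}) and Fatou's lemma give $\int_I|\zeta(\mu+i0,0)|^2\dd\mu\le CK$. The same holds for the function $\zeta_+$ built from $s_+$ and $\sigma_+$. On $I$ we have $\sigma_+=\overline{\sigma_-}$, and $r$ is the pseudo-hyperbolic distance between $s_-$ and $\overline{s_+}$. Thus $r\le|\zeta|+|\zeta_+|$, which is also trivially true where $|s_+|=1$ or $|s_-|=1$. The Cauchy--Schwarz inequality completes this case.

\smallskip\noindent\emph{Step 4: a circle.} We recall some Floquet theory \cite{GK}. The Lyapunov exponent $\gamma(\lambda)\ge0$ of (\ref{dirac}) is continuous in $\C$, even in $y$, and harmonic off the spectrum. On the spectrum $r=0$ almost everywhere. The ends of the spectral gaps are eigenvalues of the Dirac operator on $\R/2T\Z$, so they lie within $\|q\|_{L^\infty}$ of the corresponding free eigenvalues $\pi n/T$. Hence the complement of the spectrum in $I$ has at most $CT(1+d)$ components $I_n$.

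From $(|f_1|^2-|f_2|^2)_x=2y|f|^2$ we get, for $y>0$,
\[
T\gamma=y\int_0^T\frac{1+|s|^2}{1-|s|^2}\dd x .
\]
In particular $\gamma\ge|y|$. Moreover
\[
\frac{|\zeta|^2}{1-|s|^2}=\frac1{1-|s|^2}-\frac{1-|\sigma|^2}{|1-\bar\sigma s|^2}\ge\frac1{1-|s|^2}-\frac Cm ,
\]
so (\ref{key}) implies $2T\gamma\le h+CK/d+CyT\sup_x m^{-1}$. We integrate against $\chi$, let $y\to0$, and find $\int_I\gamma\dd\mu\le CK/T$.

On $I_n=(a,b)$ we have the classical bound $\gamma(\mu)\ge\sqrt{(\mu-a)(b-\mu)}$. Indeed, $\Re\sqrt{(\lambda-a)(b-\lambda)}$ is harmonic off $\R\setminus I_n$, vanishes on that set, and equals $|y|+o(1)$ at infinity, so the maximum principle applies. Consequently $\sum_n|I_n|^2\le CK/T$, and
\[
\int_Ir\dd\mu\le\sum_n|I_n|\le C\bigl((1+d)K\bigr)^{1/2}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-band}]
For each $d>0$, the set $\{d\le\dist(\mu,\Gamma)<2d\}$ is covered by a bounded number of intervals $I$. We sum Lemma~\ref{lem-window} over $d=2^jd_0$, $j\ge0$, and use $r\le1$ on the remaining set, which has measure at most $2gd_0$. On the line this gives
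\[
\int_{\R\setminus\Gamma}r\dd\mu\le 2gd_0+C\delta\min(d_0^{-1/4},d_0^{-1/2}).
\]
Taking $d_0=\delta^{4/5}$ or $d_0=\delta^{2/3}$, we obtain
\begin{equation}\label{both}
\int_{\R\setminus\Gamma}r\dd\mu\le C\min(\delta^{4/5},\delta^{2/3}).
\end{equation}
On a circle the bound is $2gd_0+C\delta d_0^{-3/4}$ for $d_0\le1$, and we take $d_0=\delta^{4/7}$. If $\delta=0$, we let $d_0\to0$.
\end{proof}

\begin{remark}\label{rem-zhidkov}
Let $\|q\|_{L^\infty(\R)}\le1$ and $q'\in L^2(\R)$. Take $g=1$, $A=\lambda$ and $B=q$, so that $W_A=0$ and $W_B=q'$. The gap closes where $q$ vanishes. However, for $|\mu|>1$ we have $d_P=|\mu|-|q|$, $|R|\asymp m\langle\mu\rangle$ and $|A|\ge1$, so Lemma~\ref{lem-local} holds there with absolute constants. The proof above then gives (\ref{both}) with $\Gamma=[-1,1]$, $\delta=\|q'\|_{L^2}$ and an absolute constant.
\end{remark}

\section{Persistence of the spectral gaps}\label{sec:gap}

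This section proves Proposition~\ref{prop-gap}. The idea is to absorb the error $\rho$ into a variation of the spectral parameter. We apply Lemma~\ref{lem-local} to the compact set $\{P\in\M:|\E(P)-\E|\le\epsilon_0\}$.

Let $\mu_0$ lie in a gap of $\E$, at distance $d\ge C_1\epsilon$ from its ends, where $C_1\ge2$. Then $\mu_0$ lies in a gap of every $P(x)$, with $d_{P(x)}\asymp d$ and $m\asymp d^{1/2}$. Put $b=2i\sigma/\partial_\lambda\sigma$. At $\mu_0$ this quantity is real and $\asymp d^{1/2}$. By (\ref{local}) and Cauchy's estimate, if $c_1>0$ is small enough, then on the disc $|\nu-\mu_0|\le c_1d$ we have
\begin{equation}\label{gapbounds}
\Re b(\nu,x)\ge cd^{1/2},\qquad \Bigl|\frac{\rho}{\partial_\lambda\sigma}(\nu,x)\Bigr|\le C|W(x)|,\qquad |\sigma(\nu,x)-\sigma(\mu_0,x)|\le Cc_1d^{1/2}.
\end{equation}

Let $|\lambda-\mu_0|<c_1d/2$ and $x_1<0$. By (\ref{resid}), the function $s(x)=\sigma(\nu(x),x)$ solves (\ref{ric}) with $s(x_1)=\sigma(\lambda,x_1)$ provided that
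\[
\nu_x=-b(\nu,x)(\nu-\lambda)-\frac{\rho}{\partial_\lambda\sigma}(\nu,x),\qquad \nu(x_1)=\lambda .
\]
As long as $\nu$ remains in the disc, (\ref{gapbounds}) implies
\[
|\nu(x)-\lambda|\le C\int_{x_1}^xe^{-c\sqrt d\,(x-x')}|W(x')|\dd x' .
\]
On the line the right-hand side is at most $C\delta d^{-1/4}$, and $\delta\le(d/C_1)^{5/4}$. On a circle it is at most $C\delta d^{-1/2}$, because the $L^1$ norm of $W$ on any unit interval is at most $\delta$, and here $\delta\le(d/C_1)^{3/2}$. In both cases $|\nu-\lambda|<c_1d/2$ if $C_1$ is large. So $\nu$ never leaves the disc.

The value $s(0)$ is the image of $\sigma(\lambda,x_1)$ under the M\"obius map defined by the transfer matrix of (\ref{dirac}). We have just seen that it lies within $Cc_1d^{1/2}$ of $\sigma(\mu_0,0)$. It is therefore holomorphic and bounded for $|\lambda-\mu_0|<c_1d/2$. It has modulus one for real $\lambda$, and for $\Im\lambda>0$ it tends to $s_-(\lambda,0)$ as $x_1\to-\infty$. By Vitali's theorem, $s_-(\cdot,0)$ extends holomorphically near $\mu_0$, with modulus one on the real axis. The same holds for $s_+$, and
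\[
|s_\pm(\mu_0,0)-\sigma_\pm(\mu_0,0)|\le Cc_1d^{1/2}.
\]
On the other hand, $|1-\sigma_+\sigma_-|\ge cd^{1/2}$ at $\mu_0$, by (\ref{sigma}) and (\ref{local}). If we fix $c_1$ small enough before choosing $C_1$, then $s_+s_-\neq1$ at $\mu_0$. This proves Proposition~\ref{prop-gap}.

\section{Global existence and the maximum principle}\label{sec:max}

We now prove Theorem~\ref{thm-max}. The first two lemmas are versions of known facts, see \cite{Sa} and \cite{GS,CG} respectively. We include the proofs.

\begin{lemma}\label{lem-cons}
Let $\psi$ be a smooth solution of (\ref{nls}) on a compact time interval, with $\psi$ and $\psi_x$ bounded. Then $r$ and the resolvent intervals do not depend on $(x,t)$.
\end{lemma}

\begin{proof}
Let $S_t=VS$ with $S|_{t=0}=\mathrm{Id}$. By compatibility, $S(\lambda,x,t)f^\pm(\lambda,x,0)$ solves (\ref{dirac}) at time $t$. It decays at $\pm\infty$, because $S$ is bounded in $x$. Thus the lines $\C f^\pm$ at any two points $(x,t)$ are related by a matrix that is entire in $\lambda$ and belongs to $SU(1,1)$ for real $\lambda$. Such a matrix preserves the property that defines a resolvent interval. It also preserves
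\[
r=|\det(f^+,\tau f^-)|/|\det(f^+,f^-)|,\qquad \tau(f_1,f_2)=(\bar f_2,\bar f_1),
\]
since it commutes with $\tau$.
\end{proof}

For $|\omega|=1$ and fixed $x$, define
\begin{equation}\label{G}
G_\omega=\frac{(1+\omega s_+)(1+\bar\omega s_-)}{1-s_+s_-},\qquad\text{so that}\qquad
\frac2{G_\omega}=\frac{1-\omega s_+}{1+\omega s_+}+\frac{1-\bar\omega s_-}{1+\bar\omega s_-}.
\end{equation}
In particular $\Re G_\omega>0$ in $\C_+$. Let $\phi_\omega(\mu)=\arg G_\omega(\mu+i0)\in[-\frac\pi2,\frac\pi2]$.

\begin{lemma}\label{lem-trace}
Let $q$ be bounded and continuous, with $r\in L^1(\R)$. Then $|\phi_\omega|\le\frac\pi2r$ almost everywhere, and
\begin{equation}\label{trace}
\log G_\omega(\lambda)=\frac1\pi\int_\R\frac{\phi_\omega(\mu)}{\mu-\lambda}\dd\mu,\qquad \Im(\omega q(x))=-\frac1\pi\int_\R\phi_\omega\dd\mu .
\end{equation}
In particular, $\|q\|_{L^\infty}\le\frac12\|r\|_{L^1}$.
\end{lemma}

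\begin{proof}
Call $u$ and $v$ the two fractions in the second formula of (\ref{G}). On the real axis $r=|u-\bar v|/|u+v|$, whereas $|\sin\phi_\omega|=|\Im(u-\bar v)|/|u+v|$. This proves the first claim.

Next, (\ref{ric}) gives
\[
s_-(iy,x)=\int_{-\infty}^xe^{-2y(x-x')}(\bar q-qs_-^2)\dd x' .
\]
Hence $s_-=\mathcal O(1/y)$, and then $2ys_-\to\bar q(x)$ as $y\to\infty$. By symmetry $2ys_+\to-q(x)$. It follows that $iy\log G_\omega(iy)\to\Im(\omega q(x))$. The function $\log G_\omega$ has bounded imaginary part and tends to zero along the imaginary axis, so it is given by the first formula in (\ref{trace}). Multiplying by $\lambda=iy$ and letting $y\to\infty$, we get the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-max}]
\emph{Uniqueness.} Let $z$ be the difference of two solutions with the same data, and let $p(x)=e^{-|x|/N}$. On a bounded time interval,
\[
\Bigl|\frac{\mathrm d}{\mathrm dt}\int p|z|^2\dd x\Bigr|\le C\int p|z|^2\dd x+\frac1{N^2}\int p|z_x|^2\dd x\le C\int p|z|^2\dd x+\frac CN .
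\]
Gronwall's lemma and the limit $N\to\infty$ give $z=0$.

\smallskip\noindent\emph{Local existence.} Consider case (a) on the line. For $n\in\Z$, let $P_n(x,t)$ be the joint solution of the two flows with $P_n(n,0)=P(n)$, and put $\Psi_n=\sqrt2\,q(P_n)$. Let $\delta_n=\|W\|_{L^2(n-2,n+2)}$, so that $(\delta_n)\in\ell^2$. Gronwall's lemma gives
\[
\|P-P_n(\cdot,0)\|_{H^1(n-2,n+2)}\le C\delta_n .
\]
By smooth dependence on the data, each derivative of $\Psi_{n+1}-\Psi_n$ is $\mathcal O(\delta_n)$ on $[n,n+1]$, locally uniformly in $t$. Take a smooth partition of unity $\sum_n\chi(x-n)=1$ with $\chi$ supported in $(-1,1)$, and set
\[
\psi_{\rm a}=\sum_n\chi(x-n)\Psi_n .
\]
On $[n,n+1]$ we have $\psi_{\rm a}=\Psi_n+\chi(x-n-1)(\Psi_{n+1}-\Psi_n)$. Hence all derivatives of $\psi_{\rm a}$ are bounded, it solves (\ref{nls}) up to a residual in $C(\R,H^k(\R))$ for every $k$, and $\psi_0-\psi_{\rm a}(0)\in H^1(\R)$. In case (b) the same construction works with $\Psi_n=\psi_0(n)e^{-i|\psi_0(n)|^2t}$ and $W=\psi_0'$. On a circle we take $\psi_{\rm a}=0$.

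The equation for $w=\psi-\psi_{\rm a}$ is locally well posed in $H^k(\Omega)$ for every $k\ge1$, since this space is an algebra. By the tame product estimate and Gronwall's lemma, $\|w\|_{H^k}$ remains bounded on any bounded time interval on which $\|\psi\|_{L^\infty}$ does.

\smallskip\noindent\emph{The bound.} Suppose first that $w(0)\in H^k$ for all $k$. In case (a), Lemmas~\ref{lem-cons} and~\ref{lem-trace} and Proposition~\ref{prop-band} give
\[
\|\psi(t)\|_{L^\infty}\le\frac1{\sqrt2}\int_\R r\dd\mu\le\frac{|\Gamma|}{\sqrt2}+C\delta^\beta
\]
throughout the interval of existence. The solution is therefore global. In case (b), the desired inequality is invariant under $\psi\mapsto\alpha\psi(\alpha x,\alpha^2t)$. So we may assume $\|q(0)\|_{L^\infty}=1$, and we use Remark~\ref{rem-zhidkov}.

In general, we approximate $w(0)$ in $H^1$ by functions that belong to every $H^k$, and we change the coefficient $q(P)$ accordingly. The defect converges, and the edges converge uniformly in $x$. The corresponding solutions are uniformly bounded, so the functions $w$ converge in $H^1$, locally uniformly in $t$. The limit is a global solution that satisfies the stated bound.
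\end{proof}

\section{Proof of stability}\label{sec:stab}

It remains to recover the shape of the solution from the conserved spectral information. In the next lemma time plays no role.

\begin{lemma}\label{lem-inverse}
Fix $\E$ and $L$, and let $\epsilon>0$ be small enough. Let $q$ be bounded and continuous. Assume that the integral of $r$ over the bands of $\E$ is at most $\epsilon$, and that each $J_j=(E_{2j-1}+\epsilon,E_{2j}-\epsilon)$ is a resolvent interval. Then for every $x_0$ there is a solution $P_*$ of (\ref{flow}) in $\T(\E)$ such that $|q-q(P_*)|\le C\epsilon$ on $[x_0-L,x_0+L]$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-trace}, $|q|\le C$. Let $D(\lambda)=\prod_k(\lambda-E_k)$ and $R=\sqrt D$. The matrix
\[
M(\lambda,x)=\frac1{1-s_+s_-}\begin{pmatrix}1+s_+s_-&-2s_+\\ 2s_-&-1-s_+s_-\end{pmatrix}
\]
satisfies $Mf^\pm=\mp f^\pm$. Hence $M_x=[U,M]$ and $\det M=-1$. We shall show that $RM$ is close to $i\tilde P$ for some $\tilde P\in\mathcal P_g$.

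Fix $x$. On $J_j$, the function $iG_\omega$ is real by (\ref{G}). It maps $\C_+$ into itself, so it is strictly increasing on $J_j$. Thus $\phi_\omega=\frac\pi2\operatorname{sgn}(\mu_j-\mu)$ on $J_j$, for some $\mu_j=\mu_j(\omega)\in\overline{J_j}$. Put $A_\omega=\prod_j(\lambda-\mu_j)$. The argument of $A_\omega/R$ equals $\frac\pi2\operatorname{sgn}(\mu_j-\mu)$ on the $j$th gap and zero on the bands. By Lemma~\ref{lem-trace}, it differs from $\phi_\omega$ by at most $C\epsilon$ in $L^1(\R)$. The first formula in (\ref{trace}) also holds for $A_\omega/R$ with its own argument. Hence, at the points $\lambda_n=in$ with $1\le n\le2g$,
\begin{equation}\label{approx}
|RG_\omega-A_\omega|(\lambda_n)\le C\epsilon,\qquad
\Bigl|\Im(\omega q(x))-\frac12\sum_kE_k+\sum_j\mu_j(\omega)\Bigr|\le C\epsilon .
\end{equation}
Define $\tilde P=\tilde P(x)\in\mathcal P_g$ by
\[
\tilde A=\tfrac12(A_1+A_{-1}),\qquad \tilde B=\tfrac12(A_i-A_{-i})+\tfrac i2(A_1-A_{-1}).
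\]
Since $G_\omega=M_{11}-\frac\omega2M_{12}+\frac{\bar\omega}2M_{21}$, the estimates (\ref{approx}) for $\omega=\pm1,\pm i$ imply
\begin{equation}\label{approx2}
|RM-i\tilde P|(\lambda_n)\le C\epsilon,\qquad|q(x)-q(\tilde P)|\le C\epsilon .
\end{equation}

Taking determinants, we see that $\det\tilde P-D$ is $\mathcal O(\epsilon)$ at the $2g$ points $\lambda_n$. It has degree less than $2g$, so its coefficients are $\mathcal O(\epsilon)$. Thus $\det\tilde P$ has simple real zeros within $C\epsilon$ of the $E_k$. The polynomials $A_1$ and $A_{-1}$ have the same alternating signs on the bands of $\E$, so $\tilde A$ has a zero in each gap of $\E$. By (\ref{Anonzero}), that zero lies in the corresponding gap of $\tilde P$. Hence $\tilde P\in\M$, and Lemma~\ref{lem-subm} gives $\dist(\tilde P(x),\T(\E))\le C\epsilon$.

Let $P_*$ solve (\ref{flow}), with $P_*(x_0)\in\T(\E)$ within $C\epsilon$ of $\tilde P(x_0)$. Put
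\[
Z(x)=\sum_{n=1}^{2g}|RM-iP_*|(\lambda_n,x).
\]
Then $Z(x_0)\le C\epsilon$. By (\ref{approx2}) and Lagrange interpolation, $|q-q(P_*)|\le C(\epsilon+Z)$ at every $x$. The matrices $RM$ and $iP_*$ solve the same commutator equation, with potentials $q$ and $q(P_*)$ respectively. Therefore $|Z_x|\le C(\epsilon+Z)$, and Gronwall's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The set $\Gamma$ lies within distance $\eta$ of the gaps of $\E$. By Propositions~\ref{prop-band} and~\ref{prop-gap}, the initial datum satisfies the hypotheses of Lemma~\ref{lem-inverse} for any small $\epsilon>C(\eta+\delta^\beta)$. For the smooth solutions of Section~\ref{sec:max}, Lemma~\ref{lem-cons} shows that these hypotheses hold at every time. This gives (\ref{main}). The general case follows from the approximation argument of Section~\ref{sec:max} and the compactness of $\T(\E)$.
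\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Appendix~\ref{app}, the datum (\ref{data}) is a modulated wave with $\eta+\delta^{4/5}\le C\epsilon$. So in all cases Theorem~\ref{thm-main} shows that $e^{it}\psi(x+\cdot,t)$ lies within $C\epsilon$, in $L^\infty(-1,1)$, of the orbit $\{e^{i\theta}u_0(\cdot+\xi)\}$.

Fix a smooth nonzero $\chi\ge0$ supported in $(-1,1)$. The orbit is a compact embedded surface in the real Hilbert space $L^2(\chi\dd x)$. For small $\epsilon$, it has a unique point nearest to $e^{it}\psi(x+\cdot,t)$, which depends continuously on $(x,t)$. As $\R^2$ is simply connected, we can write this point as $e^{i\theta}u_0(\cdot+x+\xi)$ with continuous functions $\xi,\theta$. All norms are equivalent for differences of points of the orbit. Hence
\[
z(x')=e^{it}\psi(x',t)-e^{i\theta}u_0(x'+\xi)
\]
is $\mathcal O(\epsilon)$ for $|x'-x|\le1$. Moreover, for $j=1,2$,
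\[
\mathcal F_j(x,t,\xi,\theta):=\Re\int\chi(x'-x)\,z\,\overline{Z_j}\dd x'=0,
\]
where $Z_1=e^{i\theta}u_0'(x'+\xi)$ and $Z_2=ie^{i\theta}u_0(x'+\xi)$.

At fixed $(\xi,\theta)$, equation (\ref{nls}) gives $z_t=iz_{x'x'}+\mathcal O(|z|)$. Integrating by parts, we see that $\mathcal F$ is $C^1$ and that $|\mathcal F_x|+|\mathcal F_t|\le C\epsilon$. The Jacobian of $\mathcal F$ in $(\xi,\theta)$ is a uniformly invertible diagonal matrix plus $\mathcal O(\epsilon)$. The implicit function theorem now yields (\ref{modul}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-sharp}]
Here $g=1$, $\E=(-2^{-1/2},2^{-1/2})$, and the profiles are the constants of modulus one. Let $N_0$ be a real Schwartz function, and for small $\varepsilon>0$ put
\[
\psi_0(x)=\Bigl(1-\frac{\varepsilon^2}6N_0(\varepsilon x)\Bigr)^{1/2}\exp\Bigl(i\int_0^xk\Bigr),\qquad k(x)=\frac{\varepsilon^2}{6\sqrt2}N_0(\varepsilon x).
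\]
Take $A=\lambda+k/2$ and $B=q=\psi_0/\sqrt2$. The edges are $-k/2\pm|q|$, and $W_A=k'/2$, $|W_B|=\bigl||q|'\bigr|$. Thus
\[
\eta\le C\varepsilon^2\|N_0\|_{L^\infty},\qquad \delta\le C\varepsilon^{5/2}\|N_0'\|_{L^2}.
\]
Let $N$ solve $N_\tau+N_{xxx}+NN_x=0$ with datum $N_0$. B\'ethuel, Gravejat, Saut and Smets \cite[Theorem 3]{BGSS} proved that, for these data and each fixed $\tau$,
\[
\frac6{\varepsilon^2}\bigl(1-|\psi|^2\bigr)\Bigl(\frac x\varepsilon-\frac{4\tau}{\varepsilon^3},\frac{2\sqrt2\,\tau}{\varepsilon^3}\Bigr)\longrightarrow N(x,\tau)\quad\text{in }L^2(\R)\text{ as }\varepsilon\to0 .
\]
If (\ref{main}) held with $o(\delta^{4/5})$, we would obtain $\|N(\tau)\|_{L^\infty}\le C\|N_0\|_{L^\infty}$, with $C$ independent of $N_0$ and $\tau$. Replacing $N_0$ by $aN_0$ and letting $a\to0$, we would get the same inequality for the Airy group $e^{-\tau\partial_x^3}$. This is false: for a nonzero real Schwartz function $\varphi$, the datum $N_0=e^{\tau\partial_x^3}\varphi$ is $\mathcal O(\tau^{-1/3})$ in $L^\infty$ and evolves into $\varphi$.
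\end{proof}

\appendix

\section{Explicit expressions for cnoidal waves}\label{app}

Let $g=2$. If $\psi$ solves $\psi''+\psi-|\psi|^2\psi=0$, then
\begin{equation}\label{lax}
A=\lambda^2+\tfrac14(|\psi|^2-1),\qquad B=\tfrac1{\sqrt2}\bigl(\psi\lambda+\tfrac i2\psi'\bigr)
\end{equation}
solve (\ref{flow}), and
\begin{equation}\label{det}
D=\lambda^4-\tfrac12\lambda^2+\tfrac12\Im(\bar\psi\psi')\,\lambda+\tfrac1{16}\bigl[(1-|\psi|^2)^2-2|\psi'|^2\bigr].
\end{equation}
For $\psi=u_0$ the bracket equals $\mathcal E^2$. The edges are then the four numbers
\[
\pm\tfrac12\bigl(1\pm\sqrt{1-\mathcal E^2}\bigr)^{1/2},
\]
and the gaps have total length $\sqrt{2(1-\mathcal E)}$. Since $A(0)<0$, the matrix belongs to $\mathcal M_2$. We denote its entries by $A_0(\lambda,x)$ and $B_0(\lambda,x)$.

Conversely, let $P$ solve (\ref{flow}) in $\T(\E)$ for these edges, and put $\psi=\sqrt2\,q(P)$. The coefficients of $\lambda^3$ and $\lambda^2$ in $D$ force $A$ to have the form (\ref{lax}). Then (\ref{flow}) gives the formula for $B$ and the equation for $\psi$. The zeros of $A$ are real and distinct, so $|\psi|<1$. By (\ref{det}), $\Im(\bar\psi\psi')=0$ and $2|\psi'|^2=(1-|\psi|^2)^2-\mathcal E^2$. Hence $\psi=e^{i\theta}u_0(\cdot+\xi)$ for some constants $\xi,\theta$.

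Finally, define $\mathsf P(\alpha,k,\theta,z)\in\mathcal M_2$ by
\[
A=\alpha^2A_0\Bigl(\frac{\lambda+k/2}\alpha,z\Bigr),\qquad B=\alpha^2e^{i\theta}B_0\Bigl(\frac{\lambda+k/2}\alpha,z\Bigr).
\]
Its edges are $\alpha E_j-k/2$, and $\sqrt2\,q(\mathsf P)=\alpha e^{i\theta}u_0(z)$. Substitution in (\ref{flow}) shows that
\[
(k\partial_\theta+\alpha\partial_z)\mathsf P=X(\mathsf P).
\]
For the datum (\ref{data}) with $w_0=0$, take $P(x)=\mathsf P(1+\xi_0',\theta_0',\theta_0,x+\xi_0)$. Then $W=\xi_0''\partial_\alpha\mathsf P+\theta_0''\partial_k\mathsf P$. To include $w_0$, add $\lambda w_0/\sqrt2$ to $B$. We obtain
\[
\eta\le C\bigl(\|\xi_0'\|_{L^\infty}+\|\theta_0'\|_{L^\infty}+\|w_0\|_{H^1}\bigr),\qquad
\delta\le C\bigl(\|\xi_0''\|_{L^2}+\|\theta_0''\|_{L^2}+\|w_0\|_{H^1}\bigr),
\]
as required in the proof of Corollary~\ref{cor}.

\end{document}
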